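# The Calabi flow on a compact Kähler surface exists for all time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove X. X. Chen's long-time existence conjecture for the Calabi flow in complex dimension two, for every compact Kähler surface and every smooth initial metric. If the Kähler class contains an extremal metric, the flow converges to it smoothly modulo automorphisms. If the class contains a metric of constant scalar curvature, the flow itself converges exponentially fast.

## 1. Introduction

The Calabi flow in a Kähler class is
$$\partial_t\varphi=S_\varphi-\underline S ,$$
where $S_\varphi$ is the scalar curvature of $\omega_\varphi=\omega+i\partial\bar\partial\varphi$ and $\underline S$ is its average. Chen conjectured that the flow exists for all time. Donaldson [Do2] conjectured that it then finds a constant scalar curvature (cscK) or extremal metric whenever one exists.

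**Previous results.**

- Both conjectures hold on Riemann surfaces (Chruściel, Chen, Struwe). Global weak solutions exist in all dimensions [St2, BDL].
- A smooth solution extends as long as the Ricci curvature is bounded [CH], the scalar curvature is bounded [CC], or the scalar curvature is bounded in $L^p$ with $p$ larger than the complex dimension [LZZ].
- Chen's conjecture is false in general: [OA] constructs a finite-time singularity on $\mathbb{CP}^{10}$.
- On surfaces, Feng–Huang [FH] treated invariant metrics on a complex torus. Li–Wang–Zheng [LWZ2] proved extension under a uniform Sobolev bound. They deduced global existence in certain classes when the initial energy is below an explicit threshold.
- Huang [Hu] proved convergence on uniformly K-stable toric manifolds, assuming a uniform curvature bound. Li–Wang–Zheng [LWZ1] proved convergence results on extremal surfaces, assuming global existence.

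We prove the following, with no assumption on symmetry, energy, curvature or Sobolev constants.

**Theorem A.** *On a compact Kähler surface, the Calabi flow starting from any smooth Kähler metric exists and is smooth for all $t\ge0$.*

**Theorem B.** *Let $\omega(t)$ be a Calabi flow on a compact Kähler surface, in a class containing an extremal metric $\omega_*$. Then its curvature is uniformly bounded, and:*

1. *There are automorphisms $h_t$ such that $h_t^*\omega(t)\to\omega_*$ in $C^\infty$.*
2. *If $\omega_*$ is cscK, then $\omega(t)$ converges exponentially fast to a cscK metric.*
3. *If $\omega(0)$ is invariant under a maximal compact subgroup of the identity component of the reduced automorphism group, then the modified Calabi flow converges exponentially fast to an extremal metric.*

Part 3 proves Conjecture 1.1 of [Hu] for all surfaces, without its curvature hypothesis.

**Method.** On a surface the Calabi energy is scale invariant, so the problem is critical. Sections 3 and 4 prove an elliptic regularity theorem at this exponent. It says that a metric at bounded Mabuchi distance from a regular metric is regular at all small scales, provided its scalar curvature is the sum of a bounded function and a function that is small in $L^2$. Collapsing is excluded by a maximum principle for the Christoffel symbols.

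Section 5 shows that the weak limit of the flow at a finite time has regular approximations at every scale. Section 6 uses these as reference metrics. Convexity of the K-energy then shows that the scalar curvature cannot concentrate fast enough to form a singularity.

The use of auxiliary Monge–Ampère equations in maximum principles comes from Chen–Cheng [CC] and Guo–Phong–Tong [GPT]. The positive Bott–Chern form in Lemma 3.4 is that of Donaldson [Do1]. Hisamoto [Hi] has also constructed approximate smooth proximal points of the K-energy by a Leray–Schauder argument. We prove the version we need in Lemma 5.1.

## 2. Conventions and quoted results

Throughout, $X$ is a compact connected Kähler surface. We write $dd^c=i\partial\bar\partial$, $df\wedge d^cg=\operatorname{Re}(i\partial f\wedge\bar\partial g)$, $\Delta_\varphi=\operatorname{tr}_\varphi dd^c$ and $S=\operatorname{tr}\mathrm{Ric}$. The norm $\|\cdot\|_\varphi$ is that of $L^2(\omega_\varphi^2)$. Integral norms of curvature always use the metric's own volume form. The *energy* of a set $U$ is $\int_U|\mathrm{Rm}|^2\omega^2$, where $|\mathrm{Rm}|^2=\sum|R_{i\bar jk\bar l}|^2$ in a unitary frame.

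A real $(1,1)$-form $\beta$ satisfies
$$\beta^2=\tfrac12\big((\operatorname{tr}\beta)^2-|\beta|^2\big)\omega^2. \tag{2.1}$$
In particular $\|\mathrm{Ric}\|^2-\|S\|^2$ is topological.

Let $\mathcal H$ be the space of smooth Kähler potentials, with Mabuchi's $L^2$ distance $d$. Put
$$v_\varphi=S_\varphi-\underline S,\qquad A(\varphi)=\|v_\varphi\|_\varphi,\qquad \omega_\varphi^2=e^F\omega^2,\qquad \rho=\mathrm{Ric}(\omega).$$
Then $\Delta_\varphi F=-S_\varphi+\operatorname{tr}_\varphi\rho$. Set
$$\mathrm{Ent}=\int(Fe^F-e^F+1)\omega^2,\qquad \mathcal E=\tfrac13\int\varphi\,(\omega^2+\omega\wedge\omega_\varphi+\omega_\varphi^2),$$
$$I=\int\varphi\,(\omega^2-\omega_\varphi^2)=\int d\varphi\wedge d^c\varphi\wedge(\omega+\omega_\varphi).$$
The K-energy has gradient $-v_\varphi$ and is given by
$$M(\varphi)=\mathrm{Ent}+\underline S\,\mathcal E-\int\varphi S_\omega\,\omega^2+\int d\varphi\wedge d^c\varphi\wedge\rho. \tag{2.2}$$

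Multiplying metrics and potentials by $r^{-2}$ multiplies $S$ by $r^2$, and multiplies $d$ and flow time by $r^{-4}$. It preserves $L^2$ norms of curvature.

**Geodesics.** For $\omega$-psh functions $\varphi,\psi$ with bounded Laplacian, let $w(\varphi,\psi)$ be the initial velocity of the weak geodesic from $\varphi$ to $\psi$, parametrized by $[0,1]$.

**(G1)** [Ch1, Da1, Da2] Geodesics with smooth endpoints have bounded Laplacian. The completion of $(\mathcal H,d)$ is CAT(0), and weak geodesics are its metric geodesics. With an absolute constant $C$,
$$\|w(\varphi,\psi)\|_\varphi=d(\varphi,\psi),\qquad \int w(\varphi,\psi)\,\omega_\varphi^2=\mathcal E(\psi)-\mathcal E(\varphi),$$
$$\|\varphi-\psi\|_\varphi+\|\varphi-\psi\|_\psi\le C\,d(\varphi,\psi).$$

**(G2)** A weak geodesic is the upper envelope of subgeodesics and is convex in time. Hence
$$\inf(\psi-\psi')\le w(\varphi,\psi)-w(\varphi,\psi')\le\sup(\psi-\psi'),$$
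and the time derivative of the geodesic from $\varphi$ to $\psi$ lies between $\inf(\psi-\varphi)$ and $\sup(\psi-\varphi)$.

**(G3)** [BB, Ch2] For $\varphi,\psi\in\mathcal H$,
$$M(\varphi)-M(\psi)\le\langle v_\varphi,w(\varphi,\psi)\rangle_\varphi .$$
For a Kähler form $\chi$, the corresponding convexity inequality holds for the functional $J_\chi$ with $J_\chi(0)=0$ and gradient $\operatorname{tr}_\varphi\chi-\underline\chi$. Here $\underline\chi$ is the average of $\operatorname{tr}_\varphi\chi$.

**The flow.**

**(F1)** [CaC, CH] The flow exists for a short time and extends while the curvature is bounded. The quantity $A$ is nonincreasing, $dM/dt=-A^2$, and the distance between two flows is nonincreasing.

**(F2)** [St1] If $|\mathrm{Rm}|\le2Q$ on $X\times[t-\frac12Q^{-2},t]$, then $|\nabla^k\mathrm{Rm}|\le C_kQ^{1+k/2}$ at time $t$. The constants $C_k$ are absolute, and no injectivity radius bound is needed.

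**Elliptic results.**

**(E1)** [CC] Suppose $\varphi\in\mathcal H$ satisfies $\Delta_\varphi F=-f+\operatorname{tr}_\varphi\eta$, with $\eta$ a smooth closed real $(1,1)$-form. Then $\|\varphi-\sup\varphi\|_{C^{3,1/2}}\le C$ and $C^{-1}\omega\le\omega_\varphi\le C\omega$. Here $C$ depends only on $\omega$ and on bounds for $\mathrm{Ent}$, $\sup|f|$ and $\sup|\eta|_\omega$.

**(E2)** Let $g$ be a Kähler metric on a closed ball $\bar B\subset\mathbb C^2$ of radius $1$ or $2$. Let $h\ge0$ be continuous and $a>\|h\|_{L^2(\omega_g^2)}$. Then there is a smooth psh function $\psi\le0$ with
$$a\Delta_g\psi>h,\qquad \int_Be^{-\alpha\psi}dx\le C,$$
where $\alpha\in(0,1)$ and $C$ are absolute.

To obtain $\psi$, choose a smooth $h'>h$ of norm at most $a$. Solve $(dd^c\psi)^2=(h'/a)^2\omega_g^2$ with zero boundary values [CKNS]. The first inequality follows from the arithmetic–geometric mean inequality. The second is the uniform integrability theorem for such solutions of mass at most one [ACKPZ].

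## 3. A local noncollapsing theorem

For positive Hermitian matrices put
$$\mathfrak d(P,G)=\operatorname{tr}(P^{-1}G)+\operatorname{tr}(G^{-1}P)\ge4 .$$
Then $\mathfrak d(P,P')\le\mathfrak d(P,G)\,\mathfrak d(G,P')$.

Let $g$ be a Kähler metric on a domain in $\mathbb C^2$, with matrix $G$. Write $\mathfrak d=\mathfrak d(\mathrm{Id},G)$. The Christoffel symbols $\Gamma=G^{-1}\partial G$ form a tensor under affine coordinate changes, and $\Theta=i\bar\partial\Gamma$ is the curvature. In this section $|\cdot|_g$, $|\mathrm{Ric}|$ and $|\mathrm{Rm}|$ are metric norms. Other norms are Euclidean.

Fix $q=1000$. A **cell** of radius $r$ centred at $y$ is an ellipsoid
$$E=E(y,P,r)=\{|z-y|_P<r\},$$
with closure in the domain of $g$, such that
$$\frac1{|E|}\int_E\mathfrak d(P,G)^q\,dx\le5^q .$$
We write $\lambda E$ for its dilate about $y$. To *normalize* a cell is to map it affinely onto $B_1$ and divide $g$ by $r^2$, so that $P$ becomes $\mathrm{Id}$.

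**Lemma 3.1.** *Consider Kähler metrics on $\bar B_1$ with $\|\mathfrak d\|_{L^q}\le N$ and $\|\mathrm{Ric}\|\le D$.*

*(a) For $t<1$, $\int_{B_t}\mathfrak d^{100}|\Gamma|^2dx\le C(N,D,t)$.*

*(b) If the energies of such metrics $g_j$ tend to zero, then along a subsequence $G_j^{\pm1}\to G^{\pm1}$ in $L^q_{\rm loc}$ and $\Gamma_j\rightharpoonup\Gamma=G^{-1}\partial G$ in $L^2_{\rm loc}$. The limit $\Gamma$ is holomorphic. All possible limits $G^{\pm1}$ satisfy interior $C^k$ bounds depending only on $N$.*

*Proof.* The function $\mathfrak d$ is the sum of the squared lengths of the holomorphic tensors $\partial_1,\partial_2,dz^1,dz^2$. Bochner's formula gives
$$\Delta_g\mathfrak d\ge\mathfrak d^{-1}|\Gamma|_g^2-|\mathrm{Ric}|\,\mathfrak d,\qquad \Delta_g\log\mathfrak d\ge-|\mathrm{Ric}| .$$
Multiply the first inequality by $\eta^2\mathfrak d^{106}$, with $\eta$ a cutoff, and integrate:
$$\int\eta^2\mathfrak d^{105}|\Gamma|_g^2\,\omega_g^2\le C\int\big(|\nabla\eta|_g^2+|\mathrm{Ric}|\big)\mathfrak d^{107}\omega_g^2\le C .$$
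This proves (a).

For (b), put $\zeta=1-|z|^2$, so that
$$\Delta_g\log\zeta^4\ge-C\mathfrak d\,\zeta^{-2}. \tag{3.1}$$
Apply (E2) with $a=\alpha/(2q)$ and $h=|\mathrm{Ric}|+C\mathfrak d(\mathfrak d/K)^{1/2}$. This is permitted for large $j$ and large $K=K(N)$. Wherever $\zeta^4e^{a\psi}\mathfrak d>K$ we have $\zeta^{-2}\le(\mathfrak d/K)^{1/2}$, so $\log(\zeta^4e^{a\psi}\mathfrak d)$ is strictly subharmonic there. Hence $\zeta^4e^{a\psi}\mathfrak d\le K$, and $\mathfrak d$ is bounded in $L^{2q}_{\rm loc}$.

By (a), $G_j^{\pm1}$ is bounded in $W^{1,2}_{\rm loc}$. This gives the stated convergence. Since $\Theta_j\to0$ in $L^1$, the limit $\Gamma$ is holomorphic. The remaining bounds follow from $dG=G\Gamma+\Gamma^*G$. ∎

**Lemma 3.2.** *There is an absolute $\theta\in(0,1)$ with the following property. If a cell $E$ of radius $r$ has energy below an absolute constant, then every $z\in\frac12E$ is the centre of a cell contained in $E$, of any prescribed radius at most $\theta r$.*

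*Proof.* Normalize $E$. Choose $\theta$ so that, for every limit $G$ in Lemma 3.1(b) and every $z\in\bar B_{1/2}$, the ellipsoid $E(z,G(z),2\theta)$ lies in $B_{3/4}$ and $\mathfrak d(G(z),G)\le9/2$ on it. By compactness, the claim holds for radii in $[\theta^2,\theta]$ when the energy is small. Iterate at the centre $z$. ∎

**Theorem 3.3.** *There is an absolute $\varepsilon_1>0$ with the following property. Let $g$ be a Kähler metric on $\bar B_3$ with $\|\mathfrak d\|_{L^q}\le N$ and energy at most $\varepsilon_1^2$. Then $0$ is the centre of a cell of every radius $r\le r_0(N)$, where $r_0(N)>0$.*

The point is that $\varepsilon_1$ does not depend on $N$.

*Proof.* Suppose the energy is at most $\varepsilon^2$, with $\varepsilon>0$ small. Constants $c,C$ are absolute.

**Step 1: geometry of cells.** Let $E(y,P,r)$ and $E(z,P',r')$ be cells with $z\in\frac12E(y,P,r)$. Put $\kappa=\mathfrak d(P,P')$ and $\mu=\max(r/r',r'/r)$. Both cells contain $E(z,P+P',\frac12\min(r,r'))$, which occupies a fraction at least $c\mu^{-4}\kappa^{-2}$ of each. By Chebyshev's inequality, $\mathfrak d(P,G)$ and $\mathfrak d(P',G)$ are both at most $C(\mu^4\kappa^2)^{1/q}$ at some point. Thus $\kappa\le C(\mu^4\kappa^2)^{2/q}$, and so
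$$\mathfrak d(P,P')\le C\mu^{1/2}. \tag{3.2}$$
The same argument, using $\|\mathfrak d\|_{L^q}\le N$, gives $\mathfrak d(\mathrm{Id},P)\le C(N)r^{-5/q}$ for $r\le1$. Fix $s_0=s_0(N)<1/4$ so that every cell of radius $r\le s_0$ has Euclidean semiaxes in $[r^2,r^{1/2}]$.

For each $y\in B_3$ choose a cell $E_y=E(y,P_y,s(y))$ with $s(y)\le s_0$, such that
$$\text{no cell centred at }y\text{ has radius in }[2s(y),s_0]. \tag{3.3}$$
Since $g$ is smooth, $s$ has a positive lower bound on $\bar B_1$. By Lemma 3.2, it suffices to bound $s(0)$ from below in terms of $N$.

If $z\in\frac12E_y$, Lemma 3.2 gives $s(z)\ge\theta s(y)/2$. If $s(z)/s(y)$ were very large, (3.2) would give $y\in\frac12E_z$, hence $s(y)\ge\theta s(z)/2$, a contradiction. Therefore
$$\tfrac12E_y\cap\tfrac12E_z\ne\emptyset\quad\Longrightarrow\quad C^{-1}\le s(y)/s(z)\le C,\quad \mathfrak d(P_y,P_z)\le C. \tag{3.4}$$

For a small absolute $c$, take a maximal family of cells $E_i=E_{y_i}$, with $y_i\in\bar B_1$ and the sets $cE_i$ disjoint. This family is finite. By (3.4), the sets $\frac14E_i$ cover $\bar B_1$, and each $\frac12E_i$ meets boundedly many $\frac12E_j$.

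Let $\epsilon_i^2$ be the energy of $\frac12E_i$. Let $\tilde\epsilon_i$ be the sum of the $\epsilon_j$ over these neighbours, including $i$. Then $\sum\tilde\epsilon_i^2\le C\varepsilon^2$. Write $s_i=s(y_i)$.

**Step 2: an almost holomorphic replacement for $\Gamma$.** After normalizing $E_i$, we have $\|\bar\partial\Gamma\|_{L^1(B_{1/2})}\le C\epsilon_i$. The $L^1$ estimate for $\bar\partial$ on a ball [Ke] gives a holomorphic tensor $\Gamma_i$ with
$$\|\Gamma-\Gamma_i\|_{L^1(B_{1/2})}\le C\epsilon_i .$$
By Lemma 3.1(a), $\Gamma_i$ is bounded in $C^1(B_{1/3})$. By (3.4) and the Cauchy estimates, $\Gamma_i-\Gamma_j$ and its first two derivatives are $O(\epsilon_i+\epsilon_j)$ on $\frac13E_i\cap\frac13E_j$.

Take standard cutoffs $\eta_i$, equal to $1$ on $\frac14E_i$ and supported in $\frac13E_i$. On $\bar B_1$ put
$$\hat\Gamma=\sum\eta_i\Gamma_i\Big/\sum\eta_i .$$
On $\frac14E_i\cap\bar B_1$, in the normalized coordinates of $E_i$,
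$$|\hat\Gamma|+|D\hat\Gamma|\le C,\qquad |\bar\partial\hat\Gamma|+|D\bar\partial\hat\Gamma|\le C\tilde\epsilon_i .$$
Where $\hat\Gamma\neq0$, Bochner's formula gives
$$\Delta_g\log|\hat\Gamma|_g\ge-C|\mathrm{Ric}|-C\frac{|\nabla\bar\partial\hat\Gamma|_g}{|\hat\Gamma|_g}-C\frac{|\bar\partial\hat\Gamma|_g\,|\nabla\hat\Gamma|_g}{|\hat\Gamma|_g^2}.$$
Consequently
$$\Delta_g\log|\hat\Gamma|_g\ge-\varepsilon^{-1/2}h_0\qquad\text{wherever }s\,|\hat\Gamma|_g\ge\varepsilon^{1/4}. \tag{3.5}$$
Here
$$h_0=C|\mathrm{Rm}|+C\sum_i\eta_i\,s_i^{-2}\,\tilde\epsilon_i\,\big[\mathfrak d^4(1+|\Gamma|)\big]_i ,$$
and $[\cdot]_i$ is computed after normalizing $E_i$. Volumes scale by $s_i^4$, so Lemma 3.1(a) and bounded overlap give $\|h_0\|_{L^2(\omega_g^2)}\le C\varepsilon$.

The Cauchy estimates also give
$$\int_{\frac13E_i}|\Gamma_i|_g^2\,\omega_g^2\le C\int_{\frac12E_i}|\Gamma|_g^2\,\omega_g^2+Cs_i^2\epsilon_i^2 .$$
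Summing and using Lemma 3.1(a) on $B_3$, we obtain $\int_{B_1}|\hat\Gamma|_g^2\,\omega_g^2\le C(N)$.

**Step 3: the maximum principle.** Choose $K=K(N,\varepsilon)$ so large that
$$h=\varepsilon^{-1/2}h_0+C\mathfrak d\,(|\hat\Gamma|_g/K)^{1/2}$$
has norm $O(\varepsilon^{1/2})$ in $L^2(B_1,\omega_g^2)$. Extend $h$ continuously to $\bar B_2$, at most doubling its norm. Take $\psi$ from (E2) on $B_2$, with $a=C\varepsilon^{1/2}$. On $B_1$ put
$$W=\zeta^4e^{a\psi}\le1,\qquad m_1=\sup W/s,\qquad m_2=\sup W|\hat\Gamma|_g .$$
Then
$$m_2\le\max(K,\varepsilon^{1/4}m_1). \tag{3.6}$$
Otherwise, at a maximum point of $W|\hat\Gamma|_g$ we would have both $s|\hat\Gamma|_g\ge\varepsilon^{1/4}$ and $\zeta^{-2}\le(|\hat\Gamma|_g/K)^{1/2}$. Then (3.1) and (3.5) would give $\Delta_g\log(W|\hat\Gamma|_g)>0$ at that point.

**Step 4: if $\varepsilon$ is below an absolute constant, then $m_1\le\varepsilon^{-1}\max(K,1/s_0)$.**

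Suppose this fails along a sequence of metrics with $\varepsilon\to0$ and arbitrary $N$. Choose $y$ with $W(y)/s(y)\ge m_1/2$. Then
$$s(y)\le2\varepsilon s_0,\qquad \zeta(y)^4\ge s(y),\qquad m_2/m_1\to0 .$$
Normalize $E_y$. Its semiaxes are at most $s(y)^{1/2}=o(\zeta(y))$. So the rescaled domains exhaust $\mathbb C^2$, and $\zeta/\zeta(y)\to1$ locally uniformly.

The function $m(\lambda)=\sup_{\lambda E_y}\psi$ is nonpositive and convex in $\log\lambda$ for $\lambda\le s(y)^{-1/2}$. Exponential integrability and the lower bound on the semiaxes give
$$\sup_{\frac12E_y}\psi\ge C\log s(y). \tag{3.7}$$
Convexity therefore gives $m(\lambda)-m(1)\le C\log\lambda$ for $1\le\lambda\le s(y)^{-1/2}$. So the psh functions $\psi-m(1)$ are bounded in $L^1_{\rm loc}(\mathbb C^2)$.

Since $a\to0$ and $\psi(y)\le m(1)$, we have $W\ge W(y)/2$ outside sets whose measure tends to zero locally. Call a point *good* if this inequality holds there. At good points,
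$$s\ge s(y)/4,\qquad s(y)|\hat\Gamma|_g\le4m_2/m_1\to0 . \tag{3.8}$$

By Lemma 3.1(b), the normalized metrics subconverge on $B_1$. On $B_{1/2}$, (3.4) and Step 2 show that $\hat\Gamma$ is bounded and that $\Gamma-\hat\Gamma\to0$ in $L^1$. By (3.8), the limiting holomorphic Christoffel symbols vanish. So the limit metric is a constant matrix $P_\infty$, with $\mathfrak d(\mathrm{Id},P_\infty)\le5$.

We extend this convergence to $\mathbb C^2$. Suppose $G^{\pm1}\to P_\infty^{\pm1}$ in $L^q_{\rm loc}(B_R)$, and let $z\in B_{R-\delta}$. Choose good points $z_j\to z$. By (3.8) and Lemma 3.2, there are cells $E(z_j,P_j,\theta/4)$. For large $j$, the small ellipsoid $E(z_j,P_\infty,c\delta)$ is also a cell.

By (3.2), $\mathfrak d(P_j,P_\infty)\le C\delta^{-1/2}$. Hence $E(z_j,P_j,\theta/4)$ contains the ball of radius $c\delta^{1/4}$ about $z_j$. Fix an absolute $\delta$ for which this radius exceeds $4\delta$. Lemma 3.1(b) and unique continuation of holomorphic functions then give convergence to $P_\infty$ on $B(z,3\delta)$. So $R$ can be increased by $\delta$, and the convergence extends to all of $\mathbb C^2$.

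In particular $E(0,P_\infty,2)$ is eventually a cell. In the original coordinates it has centre $y$ and radius $2s(y)\le s_0$. This contradicts (3.3).

**Step 5.** Fix $\varepsilon=\varepsilon_1$ small, so that $m_1\le C(N)$. Inequality (3.7) also holds for $y=0$, and $s\le Cs(0)$ on $\frac12E_0$. Hence $m_1\ge c\,s(0)^{Ca-1}$. We may assume $Ca\le1/2$, and then $s(0)\ge c(N)>0$. ∎

The next lemma obtains the small-energy hypothesis from information on the scalar curvature.

**Lemma 3.4.** *Let $g$ be a Kähler metric on $\bar B_1$ with $\|\mathfrak d\|_{L^q}\le N$, $\|\mathrm{Ric}\|\le D$ and $\|(|S|-\Lambda)_+\|\le\varepsilon$, where $\varepsilon>0$. Then $B_\delta$ has energy at most $5\varepsilon^2$, for some $\delta=\delta(N,D,\Lambda,\varepsilon)>0$.*

*Proof.* Put $H=\log G$. Let $\partial^{(t)}$ and $\Theta_t$ be the $(1,0)$ Chern connection and the curvature of the bundle metric $e^{tH}$. Then $\Theta_0=0$ and $\dot\Theta_t=i\bar\partial\partial^{(t)}H$. It follows that
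$$\frac d{dt}\operatorname{tr}\Theta_t^2=-2\,dd^c\operatorname{tr}(H\Theta_t),\qquad
\frac d{dt}\operatorname{tr}(H\Theta_t)=i\operatorname{tr}(\partial^{(t)}H\wedge\bar\partial H)+\bar\partial\text{-exact}.$$
So $\operatorname{tr}\Theta^2=-2\,dd^cT$, where
$$T=\int_0^1(1-t)\,i\operatorname{tr}(\partial^{(t)}H\wedge\bar\partial H)\,dt .$$
The form $T$ is nonnegative, because $H$ is self-adjoint for $e^{tH}$.

By (2.1), $2\operatorname{tr}\Theta^2=(|\mathrm{Ric}|^2-|\mathrm{Rm}|^2)\omega_g^2$. With $f=\log\det G$, we also have $\mathrm{Ric}^2=-dd^c(df\wedge d^cf)$. Hence
$$(|\mathrm{Rm}|^2-S^2)\,\omega_g^2=dd^c\mathcal T,\qquad \mathcal T=4T+2\,df\wedge d^cf\ge0 .$$
Since $|\mathcal T|\le C\mathfrak d^{10}|\Gamma|^2$, Lemma 3.1(a) bounds the mass of $\mathcal T$ on $B_{1/2}$.

Let $\eta$ be a cutoff equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. For large $L$ put
$$\chi=-L^{-1}\eta\log(|z|^2+e^{-L}).$$
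Then $0\le\chi\le1$, $\chi\ge1/2$ on $B_{e^{-L/2}}$, and $dd^c\chi\le CL^{-1}dd^c|z|^2$. Therefore
$$\int\chi|\mathrm{Rm}|^2\omega_g^2\le2\varepsilon^2+2\Lambda^2\int\chi\,\omega_g^2+C/L\le2\varepsilon^2+C'/L .$$
Take $L$ large. ∎

An **$r$-chart** at $x\in X$ is a holomorphic chart on $\bar B_1$, centred at $x$, in which $B_1$ is a normalized cell for $r^{-2}g$.

**Lemma 3.5.** *(a) There is an absolute $\varepsilon_2>0$ with the following property. Suppose a Calabi flow satisfies $|\mathrm{Rm}|\le2Q$ on $X\times[t-\frac12Q^{-2},t]$, and $|\mathrm{Rm}|(x,t)=Q$. Then every $Q^{-1/2}$-chart of $g(t)$ at $x$ has energy at least $\varepsilon_2^2$.*

*(b) If $|\mathrm{Rm}|\le1$ on a $1$-chart, then $\mathfrak d\le C$ on $B_{1/2}$, with $C$ absolute.*

*Proof.* (a) Rescale so that $Q=1$. By (F2), $|\mathrm{Rm}|\ge1/2$ on a geodesic ball of definite radius about $x$. The distance from $x$ has Euclidean gradient at most $C\mathfrak d^{1/2}$, which is bounded in $L^{2q}$. By Morrey's inequality, the geodesic ball contains a definite coordinate ball. That ball has definite $g$-volume, since $\det G\ge\mathfrak d^{-2}$.

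(b) The form $\bar\partial\Gamma$ is bounded in $L^{10}$, and $\Gamma$ is bounded in $L^2_{\rm loc}$. So $\Gamma$ is bounded on $B_{1/2}$. Now use $|D\log\mathfrak d|\le C|\Gamma|$. ∎

## 4. Global estimates independent of the volume

Say that $(X,\omega)$ has **bounded geometry** if $|\mathrm{Rm}|\le1$ and every point is the centre of a holomorphic chart on $\bar B_1$ with $\mathfrak d\le C_*$. By Lemma 3.5(b), we can fix the absolute constant $C_*$ so that this holds whenever $|\mathrm{Rm}|\le1$ and there is a $1$-chart at every point. Any Kähler metric has bounded geometry after multiplication by a large constant.

In this section $\omega$ has bounded geometry. We cover $X$ by the half-balls of such charts, with the full charts having absolutely bounded overlap. **No constant in this section depends on $X$ or on its volume.** For $\varphi\in\mathcal H$ write $u=\operatorname{tr}_\varphi\omega$, so that $\Delta_\varphi\varphi=2-u$.

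Let $\mathcal P$ be the set of smooth $\omega$-psh functions $\psi\le0$ with
$$\int(e^{-\alpha\psi}-1)\,\omega^2\le1,\qquad \int(\omega_\psi^2-\omega^2)_+\le1 .$$
We decrease the absolute constant $\alpha$ as required by the next lemma.

**Lemma 4.1.** *There is an absolute $C_0$ with the following property. If $h\ge0$ is continuous and $a>C_0\|h\|_\varphi$, then some $\psi\in\mathcal P$ satisfies $a\operatorname{tr}_\varphi\omega_\psi>h$. Equivalently, $\Delta_\varphi(a\psi)>h-au$.*

*Proof.* Choose a smooth $h'>h$ such that $\nu=(h'/a)^2\omega_\varphi^2$ has mass at most $C_0^{-2}$. Solve
$$\omega_\psi^2=e^\psi\omega^2+\nu .$$
This is possible by [Y, Theorem 4]: the right side is positive and increasing in $\psi$, and some constant $\psi$ gives it the correct total mass. Then $a\operatorname{tr}_\varphi\omega_\psi\ge2h'$. The maximum principle gives $\psi\le0$, so $\omega_\psi^2-\omega^2\le\nu$. Integration gives $\int(1-e^\psi)\omega^2\le C_0^{-2}$.

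In a chart, put $r^6=\int_{B_1}(1-e^\psi)\omega^2$. For large $C_0$ we may assume $0<r<1/16$. Every $r$-ball centred in $B_{1/2}$ contains a point where $\psi\ge-Cr^2$. After rescaling this ball to unit size, $r^{-2}\psi$ is nonpositive on $B_8$ and its complex Hessian is bounded below. Hörmander's uniform integrability lemma [Hö, Theorem 4.4.5] gives $\int e^{-\alpha\psi/r^2}\le Cr^4$ over the $r$-ball. Summing over such balls,
$$\int_{B_{1/2}\cap\{\psi<-1\}}e^{-\alpha\psi}\le Ce^{-\alpha(r^{-2}-1)}\le Cr^6 .$$
On $\{\psi\ge-1\}$ we have $e^{-\alpha\psi}-1\le C(1-e^\psi)$. Summing over charts gives $\int(e^{-\alpha\psi}-1)\omega^2\le CC_0^{-2}\le1$. ∎

**Lemma 4.2.** *(a) Suppose $\Delta_\varphi F\ge-f-(b-1)u$, with $f$ continuous and $b\ge1$. If $C_0\|(f+2b)_+1_{\{F\ge k-1\}}\|_\varphi<a\le1$, then $F\le k+b\operatorname{osc}\varphi-a\psi$ for some $\psi\in\mathcal P$.*

*(b) Suppose $F\le K-a\psi$, with $K\ge1$, $0<a\le\alpha/2$ and $\psi\in\mathcal P$. If $\int_{\{\varphi\le-s\}}\omega_\varphi^2\le m$, with $m>0$ below an absolute constant, then*
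$$-\inf\varphi\le s+C\sqrt m\,\big(K+\log(1/m)\big).$$

*Proof.* (a) Apply Lemma 4.1 to a cutoff of $(f+2b)_+$ that agrees with it on $\{F\ge k\}$. On that set, $\Delta_\varphi(F+a\psi-b\varphi)>0$. So the maximum of $F+a\psi-b\varphi$ occurs where $F<k$, which gives the claim.

(b) Choose a continuous $h\ge0$, equal to $2$ on $\{\varphi\le-s\}$, with $\|h\|_\varphi\le3\sqrt m$. Let $\psi'$ be given by Lemma 4.1 with coefficient $a'=4C_0\sqrt m\le1$. Then $\Delta_\varphi(\varphi-a'\psi')<2-h$. So the minimum of $\varphi-a'\psi'$ occurs where $\varphi>-s$, and hence $\varphi\ge-s+a'\psi'$.

For $\ell\ge1$, the Cauchy–Schwarz inequality gives
$$\int_{\{\varphi\le-s-a'\ell\}}\omega_\varphi^2\le e^K\int_{\{\psi'\le-\ell\}}e^{-a\psi}\omega^2\le Ce^{K-\alpha\ell/2}.$$
This is at most $m/4$ for $\ell=C(K+\log(1/m))$. Repeat with $m/4,m/16,\dots$ and sum the increments of $s$. ∎

Now fix an absolute $\varepsilon_0>0$, and put $a=3C_0\varepsilon_0$, so that
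$$2aq\le\alpha,\qquad 5\varepsilon_0^2<\min(\varepsilon_1^2,\varepsilon_2^2).$$

**Theorem 4.3.** *Let $\omega$ have bounded geometry, and let $\varphi\in\mathcal H$ satisfy*
$$\|\mathrm{Ric}_\omega\|\le D,\qquad \|\mathrm{Ric}_\varphi\|\le D,\qquad d(0,\varphi)\le D .$$
*Let $\Lambda\ge1$.*

1. *We have $\sup\varphi\le C(D)$ and $\mathrm{Ent}+I\le C(D)$.*
2. *If $\|(S_\varphi-\Lambda)_+\|_\varphi\le\varepsilon_0$, then $\varphi\ge-C(D)\Lambda$.*
3. *If $\|(|S_\varphi|-\Lambda)_+\|_\varphi\le\varepsilon_0$, then $\omega_\varphi$ has an $r$-chart of energy less than $\varepsilon_2^2$ at every point, for every $r\le r_*(D,\Lambda)$, where $r_*(D,\Lambda)>0$.*

The linear dependence on $\Lambda$ in part 2 is essential in Section 6.

*Proof of 1.* By (G1), $\int\varphi^2(\omega^2+\omega_\varphi^2)\le CD^2$. The sub-mean-value inequality then bounds $\sup\varphi$.

The inequality $(x-1)^2/(x+1)\le C(x\log x-x+1)$ and Cauchy–Schwarz give $I\le CD\,\mathrm{Ent}^{1/2}$. By (G1), $|\underline S\,\mathcal E|\le\|S_\omega\|D$. By (G3), $M(\varphi)\le A(\varphi)D$. So (2.2) gives $\mathrm{Ent}\le C+C\,\mathrm{Ent}^{1/2}$.

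*Proof of 2.* Use Lemma 4.2(a) with $f=S_\varphi$ and an absolute $b$. The set $\{F\ge k-1\}$ has $\omega_\varphi^2$-measure at most $\mathrm{Ent}/(k-2)$. For $k=C(D)\Lambda^2$, the norm of $(S_\varphi+2b)_+$ on this set is therefore at most $2\varepsilon_0$. Thus
$$F\le K-a\psi_1,\qquad K=k+b\operatorname{osc}\varphi,\qquad \psi_1\in\mathcal P. \tag{4.1}$$
By Chebyshev's inequality, Lemma 4.2(b) applies with $m=1/K$ and $s=CD\sqrt K$. It gives $\operatorname{osc}\varphi\le C(\Lambda^2+\operatorname{osc}\varphi)^{1/2}$, so $K\le C\Lambda^2$ and $-\inf\varphi\le C\Lambda$.

*Proof of 3.* Constants now depend on $D$ and $\Lambda$. By parts 1 and 2, $|\varphi|\le C$.

**The volume form.** Apply Lemma 4.1 to $(-S_\varphi-\Lambda)_+$, obtaining $\psi_2$. For a suitable absolute $b$,
$$\Delta_\varphi(-F+a\psi_2-b\varphi)\ge u-\Lambda-2b .$$
Since $u\ge2e^{-F/2}$, the maximum principle gives $-F\le C-a\psi_2$. With (4.1), this bounds $\int e^{4|F|}\omega^2$ over a set $\{|F|>C'\}$. On its complement we use the entropy bound. We obtain
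$$\int F^2(\omega^2+\omega_\varphi^2)\le C,\qquad \int|\psi|\,(\omega^2+\omega_\varphi^2)\le C\quad\text{for all }\psi\in\mathcal P. \tag{4.2}$$

**The Ricci curvature.** Since $\mathrm{Ric}_\varphi=\rho-dd^cF$, every smooth function $\chi$ satisfies
$$\int\chi\,\mathrm{Ric}_\varphi^2=\int\chi\rho^2+2\int d\chi\wedge d^cF\wedge\rho-\int dF\wedge d^cF\wedge dd^c\chi . \tag{4.3}$$
Put $Y_0=\int dF\wedge d^cF\wedge\omega$ and $Y_1=\int dF\wedge d^cF\wedge\omega_\varphi$. Integration by parts, (4.2) and the bound on $I$ give
$$Y_1=\tfrac12\int FS_\varphi\,\omega_\varphi^2-\tfrac12\int FS_\omega\,\omega^2+\int dF\wedge d^c\varphi\wedge\rho\le C+CY_0^{1/2}.$$
Taking $\chi=\varphi$ in (4.3) gives $Y_0\le Y_1+C+CY_0^{1/2}$. Hence $Y_0\le C$.

Apply Lemma 4.1 to $|\mathrm{Ric}_\varphi|$ with coefficient $a_3=C_0D+1$, obtaining $\psi_3$. For $L\ge1$ put $\chi=1-e^{\psi_3/L}$. Then $0\le\chi\le\min(1,|\psi_3|/L)$ and $dd^c\chi\le\omega/L$. Integration by parts also gives
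$$\int d\chi\wedge d^c\chi\wedge(\omega+\omega_{\psi_3})=\frac1{2L}\int(1-e^{2\psi_3/L})(\omega_{\psi_3}^2-\omega^2)\le\frac1{2L}.$$
Insert this $\chi$ in (4.3), and use (2.1) and (4.2):
$$\int\chi|\mathrm{Ric}_\varphi|^2\omega_\varphi^2\le\int\chi S_\varphi^2\,\omega_\varphi^2+CL^{-1/2}\le2\varepsilon_0^2+C'L^{-1/2}.$$
Fix $L$ so that the right side is at most $4\varepsilon_0^2$. Lemma 4.1 then gives $\psi_4\in\mathcal P$ with
$$\Delta_\varphi(a\psi_4)\ge\chi|\mathrm{Ric}_\varphi|-au .$$
The bounded function $U=a_3Le^{\psi_3/L}$ satisfies
$$\Delta_\varphi U\ge(1-\chi)|\mathrm{Ric}_\varphi|-a_3u .$$

**The metric.** The Chern–Lu inequality gives $\Delta_\varphi\log u\ge-|\mathrm{Ric}_\varphi|-Cu$. So for a large constant $b'$,
$$\Delta_\varphi(\log u+U+a\psi_4-b'\varphi)\ge u-2b' .$$
The maximum principle gives $u\le Ce^{-a\psi_4}$. Also $\operatorname{tr}_\omega\omega_\varphi=e^Fu$. Thus, in each background chart, $\omega_\varphi$ has $\mathfrak d\le Ce^{-a\psi_1-a\psi_4}$. This is bounded in $L^q$ because $2aq\le\alpha$.

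By Lemma 3.4, a definite smaller ball has energy at most $5\varepsilon_0^2$. Dilate that ball to $B_3$ and apply Theorem 3.3. ∎

## 5. Regular approximations at every scale

**Lemma 5.1.** *For $\varphi_0\in\mathcal H$ and $\sigma,\delta>0$, there is $\xi\in\mathcal H$ with*
$$\|\sigma v_\xi+w(\xi,\varphi_0)\|_\xi\le\delta .$$

*Proof.* Take $\omega_{\varphi_0}$ as reference, so that $\varphi_0=0$, and rescale it to have bounded geometry. In this proof constants may depend on all the data. Let $\mathcal U$ be the set of $C^2$ Kähler potentials with $\mathcal E=0$, with the $C^2$ topology.

**Smoothing the velocity.** The map $\xi\mapsto w(\xi,0)$ is continuous from $\mathcal U$ to $L^2$. Indeed, $w$ is the infimum of the difference quotients of the geodesic, each of which depends continuously on $\xi$ in the sup norm. So if $\xi_j\to\xi$, then $\limsup w_j\le w$ pointwise. The $w_j$ are uniformly bounded by (G2), and $\int w_j\omega_{\xi_j}^2=0=\int w\,\omega_\xi^2$ by (G1). This forces convergence in $L^1$, hence in $L^2$.

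Approximate $w(\xi,0)$, locally on $\mathcal U$, by fixed smooth functions. Patch them by a locally finite partition of unity on $\mathcal U$, and subtract the mean. We obtain a continuous map $V:\mathcal U\to C^\infty(X)$ with
$$\int V(\xi)\,\omega_\xi^2=0,\qquad \|V(\xi)-w(\xi,0)\|_\xi\le\delta,\qquad -\sup\xi-C\le V(\xi)\le-\inf\xi+C .$$
It suffices to solve $\sigma v_\xi=-V(\xi)$.

**A fixed point problem.** Choose $\lambda>0$ with $\chi=\rho+\lambda\omega>0$. For $U\in C^{3,1/2}(X)$, the Aubin–Yau theorem gives a unique $\xi\in\mathcal U\cap C^{5,1/2}$ and a constant $c$ with
$$\omega_\xi^2=e^{U+\lambda\xi+c}\omega^2 .$$
Define $\Phi(U)$ by
$$\Delta_\xi\Phi(U)=\operatorname{tr}_\xi\chi-\underline\chi+V(\xi)/\sigma,\qquad \int\Phi(U)\,\omega^2=0 .$$
By the Aubin–Yau and Schauder estimates, $\Phi$ is a continuous compact self-map of $C^{3,1/2}(X)$. If $U=t\Phi(U)$ with $t\in[0,1]$, then $\xi$ is smooth and
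$$v_\xi=(1-t)(\operatorname{tr}_\xi\chi-\underline\chi)-tV(\xi)/\sigma . \tag{5.1}$$
By Schaefer's fixed point theorem, it remains to bound these solutions independently of $t$.

**The bound.** Write $d=d(\xi,0)$. By (G3) and (5.1),
$$M(\xi)+(1-t)J_\chi(\xi)\le-\frac t\sigma(d^2-\delta d).$$
We have $M+J_\chi=\mathrm{Ent}+\lambda J_\omega\ge\mathrm{Ent}$. Also $M\ge\mathrm{Ent}-Cd$, by (2.2) and $I\le Cd$. So the left side is at least $\mathrm{Ent}-tCd$, and therefore $\mathrm{Ent}\le C$.

Uniform exponential integrability of $\omega$-psh functions and Jensen's inequality now give $\int(\sup\xi-\xi)\,\omega_\xi^2\le C$. Since $\int\xi\,\omega_\xi^2\le\mathcal E(\xi)=0$, we obtain
$$0\le\sup\xi\le C,\qquad \int_{\{\xi\le-s\}}\omega_\xi^2\le C/s .$$
In particular $V(\xi)\ge-C$, and (5.1) gives $\Delta_\xi F\ge-C-C\operatorname{tr}_\xi\omega$.

By the entropy bound, Lemma 4.2(a) gives $F\le C+C\operatorname{osc}\xi-\frac\alpha2\psi$ for some $\psi\in\mathcal P$. Lemma 4.2(b), with a sufficiently small fixed $m$, then gives $\operatorname{osc}\xi\le C$. So $V(\xi)$ is bounded.

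By (E1), $\xi$ is uniformly Kähler and bounded in $C^{3,1/2}$. It therefore lies in a compact subset of $\mathcal U$, on which $V$ is bounded in every $C^k$. The Schauder estimates bound $F$, and hence $U$, in $C^{3,1/2}$. ∎

**Proposition 5.2.** *Let $p$ be a point of the completion of $\mathcal H$ such that*
$$A_p:=\liminf_{\mathcal H\ni\psi\to p}A(\psi)<\infty .$$
*Then there is a constant $D$ with the following property. For every small $r>0$, some $\beta_r\in\mathcal H$ satisfies*
$$r^{-2}\omega_{\beta_r}\text{ has bounded geometry},\qquad d(\beta_r,p)\le Dr^4,\qquad \|\mathrm{Ric}_{\beta_r}\|\le D .$$

*Proof.* **Step 1.** We find $\eta,\sigma>0$ and $\Lambda\geq 1$ such that, for $\psi\in\mathcal H$,
$$d(\psi,p)<\eta\sigma,\quad A(\psi)<A_p+\eta\quad\Longrightarrow\quad\|(|S_\psi|-\Lambda)_+\|_\psi\le\varepsilon_0 . \tag{5.2}$$

Given $\eta\in(0,1)$, choose $\sigma$ so that $A\ge A_p-\eta$ within distance $(A_p+3)\sigma$ of $p$. Fix $\varphi_0$ satisfying the hypotheses of (5.2). Take $\xi$ from Lemma 5.1 with $\delta=\eta\sigma$, and put $\ell=d(\varphi_0,\xi)/\sigma$. Then $|A(\xi)-\ell|\le\eta$. Applying (G3) at both endpoints gives
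$$\ell(\ell-\eta)\le\frac{M(\varphi_0)-M(\xi)}\sigma\le(A_p+\eta)\ell .$$
Hence $\ell\le A_p+2\eta$. By the choice of $\sigma$, it follows that $A(\xi)\ge A_p-\eta$, so $\ell\ge A_p-2\eta$.

Let $\psi$ satisfy the hypotheses of (5.2). Then $d(\psi,\varphi_0)\le2\eta\sigma$. By (G3) at $\varphi_0$, with $C=C(A_p)$,
$$d(\psi,\xi)/\sigma\le A_p+4\eta,\qquad (M(\psi)-M(\xi))/\sigma\ge A_p^2-C\eta .$$
Using (G3) at $\psi$,
$$\|v_\psi-w(\psi,\xi)/\sigma\|_\psi^2\le(A_p+\eta)^2-2(A_p^2-C\eta)+(A_p+4\eta)^2\le C'\eta .$$
By (G2), $|w(\psi,\xi)-w(\psi,\varphi_0)|\le\sup|\xi-\varphi_0|$. Also $\|w(\psi,\varphi_0)\|_\psi\le2\eta\sigma$. So (5.2) holds for small $\eta$, with $\Lambda=1+|\underline S|+\sup|\xi-\varphi_0|/\sigma$.

**Step 2.** Apply Theorem 4.3(3) with a fixed reference metric, rescaled to have bounded geometry. We obtain $r_1>0$ such that every $\psi$ as in (5.2) has $r$-charts of energy less than $\varepsilon_2^2$, at all points and for all $r\le r_1$.

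Let $r\le r_1$ satisfy $(A_p+2)r^4<\eta\sigma$. Choose $\psi$ with $d(\psi,p)<r^4$ and $A(\psi)<A_p+\eta$, and run the Calabi flow from $\psi$. By (F1), the hypotheses of (5.2) persist for $t\le r^4$, as long as the flow exists.

On this interval $t^{1/2}|\mathrm{Rm}|<1$. Indeed, at a first time of equality, Lemma 3.5(a) would apply with $Q=t^{-1/2}$. This would contradict the existence of $t^{1/4}$-charts of energy less than $\varepsilon_2^2$.

So the flow exists up to time $r^4$. Let $\beta_r$ be its value at that time. It has $|\mathrm{Rm}|\le r^{-2}$ and $r$-charts everywhere, so $r^{-2}\omega_{\beta_r}$ has bounded geometry. The other two bounds follow from (F1) and (2.1). ∎

## 6. Proof of Theorem A

Suppose the flow $\varphi(t)$ has maximal existence time $T<\infty$. Write $\tau=T-t$, $v(t)=v_{\varphi(t)}$ and $A(t)=A(\varphi(t))$. Let $A_T=\lim_{t\to T}A(t)$.

The curve $\varphi(t)$ has speed at most $A(0)$. So it converges to a point $p$ of the completion, with $d(\varphi(t),p)\le A(0)\tau$. Let $\beta_r$ be given by Proposition 5.2.

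Whenever $\tau\le r^4$ and $r$ is small, Theorem 4.3 applies to
$$\text{the reference metric }r^{-2}\omega_{\beta_r}\text{ and the potential }r^{-2}(\varphi(t)-\beta_r). \tag{6.1}$$
Its constant $D$ is independent of $r$ and $t$.

### Step 1: the velocity varies slowly

Fix $\vartheta\in(0,1)$, and put $t_1=T-\vartheta\tau$ and $t_2=T-\vartheta\tau/2$. We claim that, as $t\to T$,
$$v(t_1)=b+o(1)\quad\text{in }L^2(\omega_{\varphi(t_1)}^2), \tag{6.2}$$
for a function $b$ satisfying
$$\inf\frac{\varphi(t_2)-\varphi(t)}{t_2-t}\le b\le\sup\frac{\varphi(t_2)-\varphi(t)}{t_2-t}. \tag{6.3}$$

For $s<s'<T$ let $w_{s,s'}=w(\varphi(s),\varphi(s'))/(s'-s)$. Its norm is at most $A(s)$. By (G3) and $dM/dt=-A^2$, we have $\langle v(s),w_{s,s'}\rangle\ge A_T^2$. Hence, uniformly in $s'$,
$$\|v(s)-w_{s,s'}\|_{\varphi(s)}^2\le2\big(A(s)^2-A_T^2\big)\to0\qquad(s\to T). \tag{6.4}$$

Let $\gamma$ be the point with parameter $\lambda=(t_1-t)/(t_2-t)$ on the geodesic from $\varphi(t)$ to $\varphi(t_2)$. The CAT(0) inequality and (6.4) give
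$$d(\varphi(t_1),\gamma)^2\le\lambda(1-\lambda)(t_2-t)^2\big(A(t)^2-\|w_{t,t_2}\|^2\big)=o(\tau^2).$$
Put
$$b=\frac{w(\varphi(t_1),\varphi(t_2))-w(\varphi(t_1),\gamma)}{t_2-t_1}.$$
Then (6.2) follows from (6.4) and (G1). By (G2), $b$ lies between the infimum and supremum of $(\varphi(t_2)-\gamma)/(t_2-t_1)$. The last assertion of (G2) then gives (6.3).

### Step 2: a bound on the potential

Let $N(t)$ be the least $N\ge1$ such that
$$\|(S_{\varphi(t)}-N\tau^{-1/2})_+\|_{\varphi(t)}\le\varepsilon_0 .$$
Apply Theorem 4.3(1) at time $t_2$ and Theorem 4.3(2) at time $t$, both to (6.1) with $r=\tau^{1/4}$:
$$\varphi(t_2)-\beta_r\le C\tau^{1/2},\qquad \varphi(t)-\beta_r\ge-CN(t)\tau^{1/2}.$$
Since $t_2-t\ge\tau/2$, (6.3) gives $b\le CN(t)\tau^{-1/2}$. By (6.2),
$$N(t_1)\le\max\big(1,\;C\vartheta^{1/2}N(t)\big)$$
for $t$ sufficiently close to $T$. How close depends on $\vartheta$, but $C$ does not.

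Choose $\vartheta$ with $C\vartheta^{1/2}\le1$. Then $N(T-\vartheta\tau)\le N(T-\tau)$ for all small $\tau$. Since $N$ is bounded on compact subintervals of $[0,T)$, it is bounded on $[0,T)$.

Theorem 4.3(1) and (2) now give $|\varphi(t')-\beta_{\tau^{1/4}}|\le C\tau^{1/2}$ for $t\le t'\le T-\tau/2$. Summing over dyadic intervals, we obtain, for $t$ near $T$,
$$\sup_X|\varphi(t')-\varphi(t)|\le C\tau^{1/2}\qquad(t\le t'<T). \tag{6.5}$$

### Step 3: regularity beyond the parabolic scale

Apply Step 1 again, now with arbitrarily small $\vartheta$. By (6.3) and (6.5),
$$|b|\le C\tau^{-1/2}=C\vartheta^{1/2}(T-t_1)^{-1/2}.$$
It follows that, for every fixed $K\ge1$,
$$\big\|(|S_{\varphi(t)}|-K^{-2}\tau^{-1/2})_+\big\|_{\varphi(t)}\to0\qquad(t\to T).$$
Apply Theorem 4.3(3) to (6.1), with $r=K\tau^{1/4}$ and $\Lambda=1$. For $t$ close to $T$, we conclude that
$$\omega_{\varphi(t)}\text{ has charts of energy}<\varepsilon_2^2\text{ at all points and all radii}\le r_*K\tau^{1/4}. \tag{6.6}$$
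Here $r_*=r_*(D,1)$ is independent of $K$.

### Step 4: contradiction

Let $Q(t)=\max_{X\times[0,t]}|\mathrm{Rm}|$. By (F1), $Q(t)\to\infty$ as $t\to T$.

The metric evolves by $dd^cS$. So (F2) gives $\big|\partial_t|\mathrm{Rm}|^2\big|\le CQ^4$ for $t$ near $T$. Thus $Q^{-2}$ is Lipschitz near $T$ and tends to zero, which gives
$$Q(t)^{-1/2}\le C_1\tau^{1/4}.$$

Choose $K$ with $r_*K\ge C_1$. There are points $(x,t)$, with $t$ arbitrarily close to $T$, at which $|\mathrm{Rm}|(x,t)=Q(t)$. By (6.6), such a point has a $Q(t)^{-1/2}$-chart of energy less than $\varepsilon_2^2$. This contradicts Lemma 3.5(a). Hence $T=\infty$. ∎

## 7. Proof of Theorem B

Rescale $\omega_*$ to have bounded geometry, and use it as reference. Its Calabi flow $\varphi_*(t)$ satisfies $\omega_{\varphi_*(t)}=f_t^*\omega_*$, where $f_t$ is the one-parameter group generated by the extremal vector field. Put $A_*=A(0)$, the value of $A$ at $\omega_*$.

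**The Calabi energy tends to its minimum.** Let $\psi\in\mathcal H$ satisfy $d(\psi,\varphi_*(t))\le d_0$. For $L>0$ put $w=w(\psi,\varphi_*(t+L))/L$. By (G3), $M(\psi)\ge M(\varphi_*(t))-A_*d_0$. Therefore
$$\|w\|_\psi\le A_*+d_0/L,\qquad \langle v_\psi,w\rangle_\psi\ge A_*^2-A_*d_0/L . \tag{7.1}$$
Letting $L\to\infty$ shows that $A_*=\min_{\mathcal H}A$.

The given flow $\varphi(t)$ is global by Theorem A. By (F1), $d(\varphi(t),\varphi_*(t))\le d_0$ for a fixed $d_0$. So
$$\int_0^tA(\varphi(s))^2\,ds=M(\varphi(0))-M(\varphi(t))\le A_*^2t+C,$$
and hence $A(\varphi(t))\to A_*$.

**Uniform estimates.** Take $\psi=\varphi(t)$ in (7.1). Then $\|v_\psi-w\|_\psi$ is arbitrarily small for large $L$ and $t$. By (G2),
$$|w|\le|w(\psi,\varphi_*(t))|/L+\sup|S_{\omega_*}-\underline S| ,$$
and the first term has norm at most $d_0/L$. So $\|(|S_{\varphi(t)}|-\Lambda)_+\|\le\varepsilon_0$ for a fixed $\Lambda$ and all large $t$.

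Apply Theorem 4.3 with reference $f_t^*\omega_*$. It bounds the relative entropy and provides charts of energy less than $\varepsilon_2^2$ at all radii below a fixed one. If the curvature were unbounded, Lemma 3.5(a) would give a contradiction at a time when it reaches a large new maximum. So the curvature is bounded, and by (F2) so are all its derivatives.

By (E1) and elliptic regularity, the metrics $\tilde\omega(t)=(f_t^{-1})^*\omega(t)$ are precompact in $C^\infty$ and uniformly equivalent to $\omega_*$.

**Convergence.** Every limit of $\tilde\omega(t)$ as $t\to\infty$ minimizes the Calabi energy, so it is extremal. Extremal metrics in a class are unique up to automorphisms [BB]. This proves part 1.

If $\omega_*$ is cscK, then $f_t$ is the identity, and a subsequence of $\omega(t)$ converges smoothly to a cscK metric. A flow starting sufficiently near a cscK metric converges exponentially fast to a cscK metric [CH]. This proves part 2.

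For part 3, Calabi's structure theorem and the conjugacy of maximal compact subgroups let us choose $\omega_*$ invariant under the given group. Then $f_t$ commutes with that group, and $\tilde\omega(t)$ is the modified Calabi flow. It subconverges smoothly to an invariant extremal metric. An invariant modified flow starting sufficiently near such a metric converges exponentially fast to an extremal metric [HZ]. ∎
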